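\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathbb M}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Keller--Segel equations beyond blowup]{The fully parabolic Keller--Segel equations beyond blowup: pinned aggregates and total collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We continue solutions of the two-dimensional fully parabolic Keller--Segel equations beyond blowup, without symmetry assumptions, for every mass below twice the critical one. The continuation is a subsequential limit of a model in which a small pressure prevents overcrowding. It is a classical solution apart from at most one Dirac mass at each time. We prove that a lasting Dirac mass is \emph{pinned}: in contrast with the point dynamics of the parabolic--elliptic equations, it never moves. It also never releases cells, and it absorbs the whole population at an exponential rate. Such a mass forms in finite time whenever the initial energy is low enough.
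\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Keller--Segel equations}
When their food runs out, \emph{Dictyostelium} amebas emit a chemical and crawl up its gradient until they have gathered in compact aggregates. The process does not stop there, since an aggregate goes on recruiting cells. In the model of Keller and Segel \cite{KS}, the cell density $u$ and the chemoattractant density $v$ satisfy
\begin{equation}\label{KS}
\partial_tu=\Delta u-\nabla\cdot(u\nabla v),\qquad \partial_tv=\Delta v-v+u
\end{equation}
in a smooth bounded domain $\Omega\subset\R^2$ with no-flux boundary conditions, or on a flat torus. The mass of $u$ is conserved, and the energy
$$
\E(u,v)=\int\Big(u\log u-uv+\tfrac12|\nabla v|^2+\tfrac12v^2\Big)
$$
decreases. The critical mass is $4\pi$ in $\Omega$ and $8\pi$ on a torus. Below it solutions are bounded \cite{NSY}, and above it they may be unbounded \cite{HW}. Radial solutions can blow up in finite time \cite{HV,MW}, and a Dirac mass forms at every isolated blowup point \cite{NSS}; see \cite{HeW} for a recent account. The birth of an aggregate thus ends the classical solution.

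Numerical schemes do run past this time. Badia, Bonilla and Guti\'errez-Santacreu \cite{BBG} built finite element methods that preserve positivity and mass and, in one case, an energy law. In their blowup tests the cells end up on one macroelement, where the density saturates at order $h^{-2}$. They call this effect \emph{locking}. It raises the question of which evolution an approximation of \eqref{KS} describes after blowup, when its smallest length tends to zero.

For the parabolic--elliptic equations, where $\partial_tv$ is dropped, much is known. Vel\'azquez \cite{V} formally derived a limit in which Dirac masses grow and travel. Measure-valued limits were constructed by Dolbeault and Schmeiser \cite{DS} and by Luckhaus, Sugiyama and Vel\'azquez \cite{LSV}. These constructions rest on the symmetrization of $u\nabla v$ \cite{SS}, which is lost when $v$ has memory. For \eqref{KS}, the only continuation known to us is given by the generalized supersolutions of Zhigun \cite{Z}. That notion replaces the first equation by an inequality, and it does not say where the singular mass sits or how it evolves.

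Here we answer the question for all masses below twice the critical one, for the approximation that replaces $\Delta u$ by $\Delta(u+\eps^2u^2)$. The length $\eps$ plays the role of the mesh size. Along a subsequence, the densities converge to a weakly continuous family of measures $\mu(t)$, $t\ge0$, which solves \eqref{KS} classically off at most one point at each time. There is a time $T_*$, finite for data of low energy, before which $\mu(t)$ has no atom for almost every $t$. After it,
$$
\mu(t)=\alpha(t)\,\delta_{x_*}+u(t),\qquad\text{with $x_*$ independent of $t$.}
$$
The function $\alpha$ is continuous and strictly increasing, and it converges exponentially to the total mass. These are Theorems \ref{th:limit} and \ref{th:growth}. We do not treat larger masses or the schemes of \cite{BBG} themselves. Nor do we prove that the limit is unique, or that $T_*$ is the first blowup time.

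The reason for pinning is friction. A moving aggregate of size $\eps$ is held back by its own chemical trail, with a coefficient of order $\log(1/\eps)$. This mechanism is familiar from Ginzburg--Landau vortices \cite{JS,SaS}, and we claim no novelty for the heuristic. The difficulty is that a growing aggregate may also \emph{release} an energy of order $\log(1/\eps)$, which could pay for motion at unit speed. The energy law alone therefore does not give pinning. We attach a center to the aggregate at each scale, express its velocity through $\partial_tv$, and show that these velocities cancel when averaged over the scales.

Several tools have precedents. Localized energies go back to \cite{NSS}. Bounds for the energy in terms of its dissipation were used for radial solutions in \cite{W13,MW,MLL}. The argument by minimal mass in Section \ref{sec:growth} is in the spirit of \cite{KM}.

\subsection{Notation}
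We write $X\lesssim Y$ for $X\le CY$, and $O(Y)$ for a quantity whose modulus is at most $CY$. Constants never depend on $\eps$ or on time. The weak Lebesgue space is $L^{2,\infty}$, and $B_r(z)$ is a disc in a coordinate chart, with $B_r=B_r(0)$. The \emph{mass} of a set is the integral of $u$ over it. Throughout, $\eps$ is small and $\ell=\log(1/\eps)$.

\subsection{Layout}
Section \ref{sec:constr} sets up the approximation. Section \ref{sec:bounds} controls it in terms of its dissipation. In Section \ref{sec:pin} we prove pinning and pass to the limit. Section \ref{sec:growth} describes the growth of the aggregate.

\section{Construction of the approximations}\label{sec:constr}

\subsection{Hypotheses}
Let $\Sigma$ be a flat torus, or the double of a smooth bounded domain $\Omega\subset\R^2$, that is, two copies of $\Omega$ glued along $\partial\Omega$. No-flux solutions in $\Omega$ are even solutions on the double. Near $\partial\Omega$ we obtain charts by mapping conformally onto a half-disc and reflecting. Thus $\Sigma$ has a finite atlas in which the metric is $a(x)|dx|^2$ and the area is $dA=a\,dx$, with $a$ Lipschitz and $1\le a\le2$. We translate charts freely, and fix $r_0\in(0,1)$ so that each point is the center of a chart containing $B_{20r_0}$.

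The data $u_0>0$ and $v_0\ge0$ are smooth; in the second case they are smooth on $\bar\Omega$ and satisfy the boundary conditions. We assume
\begin{equation}\label{mass}
8\pi\le M=\int_\Sigma u_0\,dA<16\pi .
\end{equation}
In $\Omega$ this means $4\pi\le\int_\Omega u_0<8\pi$. Put $\delta=(16\pi-M)/16$. We often use that two sets of mass at least $8\pi-2\delta$ must meet, and that the complement of such a set has mass at most $8\pi-\delta$.

Let $N_0\ge\|v_0-\Delta v_0\|_{L^1}$. The constants in \eqref{vbounds} and in Lemmas \ref{lm:sub}, \ref{lm:conc} and \ref{lm:calm} depend on the data only through $M$ and $N_0$. The life span of the classical solution of \eqref{KS} is denoted by $T_{\max}$.

\subsection{The regularized problem}
With $p(u)=u+\eps^2u^2$ and the same data, consider
\begin{equation}\label{KSe}
\partial_tu+\nabla\cdot J=0,\qquad J=u\nabla v-\nabla p(u),\qquad \partial_tv=\Delta v-v+u .
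\end{equation}
A regularization of this kind is used in \cite{LSV}. Since $u/p'(u)$ is bounded, \eqref{KSe} has a global classical solution with $u>0$ and $v\ge0$ \cite{TW,ISY}; the proof is the same on a torus. By continuous dependence on parameters \cite{A}, it converges to the classical solution of \eqref{KS} on compact subintervals of $[0,T_{\max})$. We omit the index $\eps$ until we pass to the limit.

We have $J=-u\nabla w$ with $w=\log u+2\eps^2u-v$. Hence $\E_\eps=\E+\eps^2\int u^2\,dA$ obeys
$$
\frac{d}{dt}\E_\eps=-\D,\qquad \D=\int_\Sigma\Big(|\partial_tv|^2+\frac{|J|^2}{u}\Big)dA .
$$
Set $\D_+=1+\D$. For Lipschitz $\varphi$ and $s<t$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{transport}
\Big|\int_\Sigma\varphi\,\big(u(t)-u(s)\big)\,dA\Big|\lesssim \mathrm{Lip}(\varphi)\int_s^t\D^{1/2}.
\end{equation}
We call the last integral the \emph{path length} from $s$ to $t$.

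\begin{lemma}[Basic bounds]
For all $t\ge0$ and $q<\infty$,
\begin{equation}\label{vbounds}
\|v(t)\|_{L^q}\le C_q,\qquad \|\nabla v(t)\|_{L^{2,\infty}}\le C .
\end{equation}
Moreover,
\begin{equation}\label{budget}
\E_\eps\ge-C(\Sigma,M)\,\ell\qquad\text{and}\qquad\int_0^\infty\D\,dt\lesssim\ell .
\end{equation}
\end{lemma}

\begin{proof}
Put $u(t)=v_0-\Delta v_0$ for $t<0$, so that $v(t)=\int_0^\infty e^{-s}e^{s\Delta}u(t-s)\,ds$. As maps from $L^1$ to $L^q$, the operators $e^{s\Delta}$ and $\nabla e^{s\Delta}$ have norms $O(1+s^{-1+1/q})$ and $O(1+s^{-3/2+1/q})$ \cite[Lemma 1.3]{W10}. This gives the first bound. Splitting the integral at $s=r^2\le1$ writes $\nabla v$ as a term of size $O(r)$ in $L^1$ plus a term of size $O(1/r)$ in $L^\infty$, which gives the second.

The Green function of $1-\Delta$ has a logarithmic singularity, so
$$
\int uv-\tfrac12\|v\|_{H^1}^2\le\tfrac12\int u\,(1-\Delta)^{-1}u\lesssim\log(2+\|u\|_{L^2}).
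$$
Therefore $\E_\eps\ge\eps^2\|u\|_{L^2}^2-C\log(2+\|u\|_{L^2})\ge-C\ell$.
\end{proof}

In a chart, and with Euclidean operators, \eqref{KSe} reads
\begin{equation}\label{local}
a\,\partial_tu+\nabla\cdot J=0,\qquad -\Delta v=au-f,\qquad f=a(\partial_tv+v).
\end{equation}
We set $d(B)=\int_B(f^2+|J|^2/u)\,dx$, so that $d(B)\lesssim\D_+$. To \emph{rescale by $r$} means to pass to $r^2u(rx,t_0+r^2t)$ and $v(rx,t_0+r^2t)$. This replaces $\eps$ by $\eps/r$ and $d$ by $r^2d$. It preserves masses, the bound on $\nabla v$ in \eqref{vbounds}, and the time integral of the dissipation.

\section{Bounds in terms of the dissipation}\label{sec:bounds}

\subsection{Subcritical discs}
Let $\varphi\in C_c^\infty(B_2)$ with $0\le\varphi\le1$, and let $z>0$. For each $\theta>0$,
\begin{equation}\label{cutoff}
\int z\,|\nabla v|\,|\nabla\varphi^{10}|\le\theta\|\nabla(\varphi^5\sqrt z)\|_{L^2}^2+C_{\theta,\varphi}\int_{\operatorname{supp}\varphi}z .
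\end{equation}
Indeed, $\nabla v$ is bounded in $L^{3/2}(B_2)$. By the H\"older and Gagliardo--Nirenberg inequalities, with norms taken over $\operatorname{supp}\varphi$,
$$
\|z\varphi^9\|_{L^3}\le\|z\varphi^{10}\|_{L^4}^{8/9}\|z\|_{L^1}^{1/9}\lesssim\|z\|_{L^1}^{1/3}\|\nabla(\varphi^5\sqrt z)\|_{L^2}^{4/3}.
$$

\begin{lemma}[Bounds below $8\pi$]\label{lm:sub}
Let $\sigma>0$. If at some time the mass of $B_{2r}$ is at most $8\pi-\sigma$, then
$$
\int_{B_r}\Big(\frac{|\nabla u|^2}{u}+\eps^2|\nabla u|^2+u^2\Big)dx\le C_\sigma\big(d(B_{2r})+r^{-2}\big).
$$
\end{lemma}

\begin{proof}
Rescale to $r=1$; now $\eps>0$ is arbitrary.

\emph{Step 1: small mass.} Let $m$ be the mass of $B_2$, take $\varphi=1$ on $B_1$, and put $I=\int\varphi^{10}p'(u)|\nabla u|^2/u$. By \eqref{local},
$$
I=\int\varphi^{10}u(au-f)-\int u\nabla v\cdot\nabla\varphi^{10}-\int\varphi^{10}J\cdot\frac{\nabla u}{u}.
$$
Sobolev's inequality gives $\int\varphi^{10}u^2\lesssim\|\nabla(\varphi^5u)\|_{L^1}^2\lesssim mI+m^2$. Using \eqref{cutoff}, we find $\eta_0>0$ such that
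\begin{equation}\label{small}
I+\int\varphi^{10}u^2\lesssim d(B_2)+m\qquad\text{if }m\le\eta_0 .
\end{equation}

\emph{Step 2: no concentration.} We claim that, for some $\kappa=\kappa(\sigma)>0$, each disc centered in $B_1$ with radius $s=\kappa(1+d(B_2))^{-1/2}$ has mass at most $\eta_0$. The lemma follows, since summing the rescaled \eqref{small} over a cover with bounded overlap gives the bound $C(d(B_2)+s^{-2})$.

Suppose the claim fails for a sequence of states with $\kappa_n\to0$, and let $K_n=\kappa_n^{-1/2}$. Start with an offending disc. As long as possible, replace the current disc $B_\varrho(z)$ by a disc of radius $\varrho/2$ and mass above $\eta_0$ centered in $B_{K_n\varrho}(z)$. This process stops because $u$ is bounded, and the centers remain in $B_{3/2}$. Rescale the last disc to $B_1$. Then $d(B_{K_n})\to0$, and all discs of radius $1/2$ centered in $B_{K_n}$ have mass at most $\eta_0$.

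By \eqref{small}, $\nabla\sqrt{u_n}$ and $u_n$ are bounded in $L^2(B_{K_n/2})$. Along a subsequence, $a_n$ tends to a constant $a_0$ and $u_n\to U$ in $L^q_{\rm loc}$ for all $q<\infty$. Here $U\in L^1\cap L^2(\R^2)$ and $0<a_0\int U\le8\pi-\sigma$. The weak limit $V\in L^{2,\infty}(\R^2)$ of $\nabla v_n$ is curl-free and satisfies $-\nabla\cdot V=a_0U$, so it is the Newtonian field of $a_0U$. Finally,
$$
\nabla(u_n+\eps_n^2u_n^2)=u_n\nabla v_n-J_n\to UV
$$
in distributions. If $\eps_n\to\infty$, then $U$ is constant, which is impossible. So we may assume $\eps_n\to\eps_0<\infty$. Test the limit equation with a cutoff of the field $x$, symmetrize, and remove the cutoff. This gives
$$
2\int(U+\eps_0^2U^2)=\frac{a_0}{4\pi}\Big(\int U\Big)^2 .
$$
Hence $a_0\int U\ge8\pi$, a contradiction.
\end{proof}

Write $Q_s=B_s\times(-s^2,s^2)$.

\begin{lemma}[Regularity below $8\pi$]\label{lm:reg}
Let $\sigma>0$, $r\ge\sqrt\eps$ and $t_0\ge4r^2$. Assume that the mass of $B_{2r}$ is at most $8\pi-\sigma$ for $|t-t_0|\le4r^2$. After rescaling by $r$ and subtracting a constant from $v$, both $u$ and $v$ are bounded in $C^{2+\gamma,1+\gamma/2}(Q_1)$. The bound and $\gamma>0$ are independent of $\eps$, $r$ and $t_0$.
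\end{lemma}

\begin{proof}
After rescaling, $a\,\partial_tv=\Delta v+au-g$, with $g$ bounded in $L^\infty_tL^q_x(Q_2)$ for all $q<\infty$. Smoothly weighted means of $v$ have bounded time derivatives. By \eqref{vbounds}, we may thus subtract a constant so that $v$ is bounded in the same spaces. With $e=a(u\log u-u+\eps^2u^2-uv)+\frac12|\nabla v|^2$, we have
\begin{equation}\label{locen}
\partial_te+\nabla\cdot(wJ-\partial_tv\,\nabla v)=-\frac{|J|^2}{u}-a|\partial_tv|^2-g\,\partial_tv .
\end{equation}
Put $d_s=1+\int_{B_s}(|\partial_tv|^2+|J|^2/u)$ and $\Lambda(s)=\int_{-s^2}^{s^2}d_s\,dt$. By \eqref{budget} and the assumption on $r$, the rescaled $\eps$ satisfies $\eps\Lambda(2)\lesssim1$.

Let $3/2\le s<s+h\le2$ and $B=B_{s+h/2}$. Lemma \ref{lm:sub} on discs of radius $h/8$, together with elliptic regularity, gives
$$
\|u\|_{L^2(B)}^2+\eps^2\|\nabla u\|_{L^2(B)}^2+\|\nabla v\|_{H^1(B)}^2\lesssim h^{-C}d_{s+h}.
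$$
Interpolating with the bounds on $\|u\|_{L^1}$ and $\|\nabla v\|_{L^{3/2}}$, we get
$$
\int_B(u^{3/2}+|\nabla v|^2)\lesssim h^{-C}d_{s+h}^{1/2},\qquad \eps^2\int_Bu^3\lesssim h^{-C}d_{s+h}.
$$
Hence $\int_B(|e|+uw^2+|\nabla v|^2)\lesssim h^{-C}(d_{s+h}^{1/2}+\eps^2d_{s+h})$. Testing \eqref{locen} with a cutoff between $Q_s$ and $Q_{s+h/2}$ yields
$$
\Lambda(s)\le Ch^{-C}\big(\Lambda(s+h)^{3/4}+\eps\Lambda(2)\big)\le\tfrac12\Lambda(s+h)+C'h^{-C'} .
$$
The usual iteration \cite[Lemma 6.1]{G} gives $\Lambda(3/2)\lesssim1$. Thus $u$ and $\Delta v$ are bounded in $L^2(Q_{4/3})$, and $\eps^2u^3$ is bounded in $L^1(Q_{4/3})$.

Now test the equation for $u$ with $\varphi^{10}u^{q-1}$, where $\varphi$ is a space-time cutoff. By \eqref{cutoff} and Ladyzhenskaya's inequality, $\zeta=\varphi^5u^{q/2}$ satisfies
$$
\frac d{dt}\int a\zeta^2+c\int|\nabla\zeta|^2\le C_q\|\Delta v\|_{L^2(B_{4/3})}^2\int\zeta^2+C_{q,\varphi}\int_{\operatorname{supp}\varphi}(u^q+\eps^2u^{q+1}).
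$$
Gronwall's lemma with $q=2$ bounds $u$ in $L^4$ on a smaller cylinder. Then $q=3$ bounds it in $L^6$, and parabolic regularity bounds $\nabla v$ in $L^\infty$. With the drift bounded, the same test gives
$$
\iint_{Q_s}u^{2q}\le\Big(C(q/h)^C\iint_{Q_{s+h}}(1+u)^{q+1}\Big)^2,
$$
and Moser's iteration bounds $u$. The equation for $u$ is now uniformly parabolic, so the De Giorgi--Nash and Schauder estimates \cite{LSU} finish the proof.
\end{proof}

\subsection{Concentrated states}
Fix a time. Let $\lambda$ be the least radius of a geodesic ball of mass $8\pi-\delta$, and let $y$ be the center of such a ball. In a chart centered at $y$, let $m(r)$ be the mass of $B_r$; note that $m(\lambda)\ge8\pi-\delta$. Set
$$
\rho=r_0\D_+^{-1/2},\qquad G(m)=\frac{m^2}{4\pi}-2m .
$$
The next lemma expresses that the state is nearly stationary below the length $\rho$.

\begin{lemma}[Structure of a concentrated state]\label{lm:conc}
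There is $\kappa_0>0$ with the following properties. If $\lambda>\kappa_0\rho$, then $\E_\eps\ge-C\D_+^{1/8}$. If $\lambda\le\kappa_0\rho$, then $\eps\lesssim\lambda$, and there is $\bar m\in[8\pi,C]$ such that
\begin{gather}
\int_\lambda^\rho|m(r)-\bar m|\,\frac{dr}{r}\lesssim1,\label{neck}\\
\E_\eps\ge-C\frac{\eps^2}{\lambda^2}\log\frac1\lambda-C\D_+^{1/8},\label{enlow}\\
\Big|\int_{\lambda<|x|<\rho}\partial_tv\,\frac{x}{|x|^2}\,dx\Big|\lesssim\D_+^{1/2}.\label{force}
\end{gather}
\end{lemma}

The Cauchy--Schwarz inequality would give \eqref{force} with an extra factor $\log^{1/2}(\rho/\lambda)$. The gain of this factor is what pins the aggregate.

\begin{proof}
\emph{Step 1: the outer region.} Discs of radius at most $\lambda/2$, and discs that miss $B_\lambda$, have mass at most $8\pi-\delta$. Let $\Sigma'=\Sigma$ in the first case and $\Sigma'=\Sigma\setminus B_\rho$ in the second. Lemma \ref{lm:sub} on discs of radius comparable to $\rho$ gives $\|u\|_{L^2(\Sigma')}\lesssim\D_+$. Hence
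$$
\int_{\Sigma'}uv\,dA\le\|u\|_{L^{16/15}(\Sigma')}\|v\|_{L^{16}}\lesssim\D_+^{1/8},
$$
and $\Sigma'$ contributes at least $-C\D_+^{1/8}$ to $\E_\eps$. This settles the first case, so we assume $\lambda\le\kappa_0\rho$.

\emph{Step 2: $v$ is nearly radial.} Let $s_j=2^{j-n}\rho$, with $n$ such that $\lambda\le s_0<2\lambda$. Put $A_0=B_{s_0}$ and $A_j=B_{s_j}\setminus B_{s_{j-1}}$ for $1\le j\le n+1$, and let $\beta_j$ be the mass of $A_j$. Lemma \ref{lm:sub} and H\"older's inequality give
\begin{equation}\label{annuli}
\|u\|_{L^2(A_j)}\lesssim s_j^{-1},\qquad \|u\|_{L^{4/3}(A_j)}+\|f\|_{L^{4/3}(A_j)}\lesssim s_j^{-1/2}\big(\beta_j^{1/2}+s_j/\rho\big).
\end{equation}
Let $\bar v$ be the angular mean of $v$, and $\tilde v=v-\bar v$. The Sobolev--Poincar\'e inequality and \eqref{vbounds} give $\|\tilde v\|_{L^4(A_j)}\lesssim s_j^{1/2}\min\{1,\|\nabla\tilde v\|_{L^2(A_j)}\}$. Test $-\Delta v=au-f$ with $\chi^2\tilde v$, where $\chi$ is a radial cutoff between $B_\rho$ and $B_{2\rho}$. We obtain
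$$
\|\nabla\tilde v\|_{L^2(B_\rho)}^2\lesssim1+\sum_{j\le n}\big(\beta_j^{1/2}+s_j/\rho\big)\|\nabla\tilde v\|_{L^2(A_j)} .
$$
Since $\sum\beta_j\le M$, this proves the first part of
\begin{equation}\label{radial}
\|\nabla\tilde v\|_{L^2(B_\rho)}+\int_{B_\rho}u|\tilde v|\lesssim1,\qquad \bar v'(r)=-\frac{m(r)}{2\pi r}+O(1/\rho).
\end{equation}
The second part follows by integrating \eqref{local} over $B_r$. Note also that $m(r)\lesssim r/\lambda$ for $r\le\lambda$, by \eqref{annuli}.

\emph{Step 3: Pohozaev's identity.} For a Lipschitz field $X$ that vanishes outside $B_\rho$, \eqref{local} gives
\begin{equation}\label{poh}
\int aJ\cdot X=\int\Big(\nabla v\otimes\nabla v-\tfrac12|\nabla v|^2I\Big):\nabla X+\int f\,\nabla v\cdot X+\int p(u)\,\nabla\cdot(aX).
\end{equation}
For $\lambda\le r_1<r_2\le\rho$, choose $X=x\int_{r_1}^{r_2}\mathbf 1_{|x|<r}\,dr/r$. By \eqref{radial}, the terms with $J$ and $f$ are $O(1)$. The first term on the right equals
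$$
-\frac12\int_{r_1<|x|<r_2}|\bar v'|^2\,dx+O(1)=-\int_{r_1}^{r_2}\frac{m(r)^2}{4\pi}\frac{dr}r+O(1),
$$
because the mixed terms in $\bar v$ and $\tilde v$ integrate to zero. With $P(r)=\eps^2\int_{B_r}u^2\,dA$ and \eqref{annuli}, we arrive at
\begin{equation}\label{virial}
\int_{r_1}^{r_2}\big(G(m(r))-2P(r)\big)\frac{dr}r=O\Big(1+\frac{\eps^2}{r_1^2}+r_2\frac{\eps^2}{\lambda^2}\Big).
\end{equation}
Now $P(\lambda)\gtrsim\eps^2/\lambda^2$. Taking $r_2=2r_1=\kappa_0^{-1/2}\lambda$ gives $\eps^2/\lambda^2\lesssim1+\kappa_0^{1/2}\eps^2/\lambda^2$. Thus $\eps\lesssim\lambda$ if $\kappa_0$ is small.

It follows that $P(\rho)\lesssim\eps^2/\lambda^2\lesssim1$ and $P(\rho)-P(r)\lesssim\lambda^2/r^2$. Define $\bar m\ge8\pi$ by $G(\bar m)=2P(\rho)$. By \eqref{virial}, the monotone function $G(m(r))-G(\bar m)$ has bounded integral against $dr/r$ over every subinterval of $[\lambda,\rho]$. Since $G'\ge1$ on $[7\pi,\infty)$, this proves \eqref{neck}.

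\emph{Step 4: the energy.} Let $s\in[\lambda,\rho]$ minimize $|m(s)-\bar m|$. Then $|m(r)-m(s)|\le|m(r)-\bar m|$, and \eqref{neck} gives
$$
\int_{\lambda<|x|<s}u\log\frac{|x|}\lambda\,dA+\int_{s<|x|<\rho}u\log\frac\rho{|x|}\,dA\lesssim1 .
$$
Thus $\sum_{j\le n}\beta_jk_j\lesssim1$, where $k_j=\min\{j,n-j\}$. Since $-\beta\log\beta\le\beta k+e^{-k}$, we get $\sum_{j\le n}\beta_j\log\beta_j\ge-C$. Jensen's inequality on each $A_j$ then yields
$$
\int_{B_\rho}u\log u\,dA\ge2\int_\lambda^\rho m(r)\frac{dr}r-C .
$$
By \eqref{vbounds}, $\bar v(\rho)\lesssim\log(2/\rho)$. Hence \eqref{radial} gives
$$
\int_{B_\rho}uv\,dA\le\int_\lambda^\rho\frac{m^2}{2\pi}\frac{dr}r+C\log\frac2\rho,\qquad \frac12\int_{B_\rho}|\nabla v|^2\ge\int_\lambda^\rho\frac{m^2}{4\pi}\frac{dr}r-C .
$$
So $B_\rho$ contributes at least $-G(\bar m)\log(\rho/\lambda)-C\log(2/\rho)$ to $\E_\eps$. With Step 1, this proves \eqref{enlow}.

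\emph{Step 5: the balance of forces.} In \eqref{poh}, take $X$ to be a unit vector times a cutoff $\chi$ between $B_{\rho/2}$ and $B_\rho$. All terms except the one with $f$ are $O(1/\rho)$, so $|\int\chi f\nabla v|\lesssim1/\rho$. By \eqref{radial} and \eqref{neck},
$$
\Big\|\chi\nabla v+\frac{\bar m}{2\pi}\frac{x}{|x|^2}\mathbf 1_{\lambda<|x|<\rho}\Big\|_{L^2}\lesssim1 .
$$
Since $\|f\|_{L^2}\lesssim1/\rho$ and $f=a(0)\partial_tv+O(|x||\partial_tv|+v)$, we obtain \eqref{force}.
\end{proof}

\section{Pinning and passage to the limit}\label{sec:pin}

\subsection{Motion of the aggregate}
Given $L\ge2$, let $t_L\in[0,\infty]$ be the first time at which $\E_\eps\le-L$. We call a time $t\ge t_L$ \emph{calm} if $\D_+(t)\le\E_\eps(t)^4$, and \emph{fast} otherwise. The calm times form a closed set.

\begin{lemma}[Calm and fast times]\label{lm:calm}
There is $L_0$ such that, for $L\ge L_0$,
\begin{equation}\label{fast}
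\int_{\rm fast}dt\lesssim L^{-3},\qquad \int_{\rm fast}\D_+^{1/2}\,dt\lesssim L^{-1}.
\end{equation}
At calm times the second case of Lemma \ref{lm:conc} holds, with $\eps\lesssim\lambda\lesssim\eps\ell^{1/2}$ and $\rho\gtrsim\ell^{-2}$.
\end{lemma}

\begin{proof}
At fast times, $1\le2\D/\E_\eps^4$ and $\D_+^{1/2}\le2\D/\E_\eps^2$. Since $\D=-d\E_\eps/dt$, integration gives \eqref{fast}. At calm times, $\D_+^{1/8}\le|\E_\eps|^{1/2}$. For large $L_0$ this excludes the first case of Lemma \ref{lm:conc}, and \eqref{enlow} gives $1\lesssim\eps^2\ell/\lambda^2$. The bound on $\rho$ follows from \eqref{budget}.
\end{proof}

\begin{lemma}[Pinning]\label{lm:pin}
Let $T\ge1$, let $L$ be large, and let $\eps$ be small depending on $T$. For any calm times $t_1<t_2\le T$,
\begin{equation}\label{pin}
\operatorname{dist}\big(y(t_1),y(t_2)\big)\lesssim\frac1L+\Big(\frac{T\log\ell}{\ell}\Big)^{1/2}.
\end{equation}
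\end{lemma}

\begin{proof}
Let $s<t$ be calm, and let $R=\operatorname{dist}(y(s),y(t))$. Apply \eqref{transport} to $\min\{\operatorname{dist}(\cdot,y(s)),R\}$. Since $2(8\pi-\delta)>M$, we get
\begin{equation}\label{crude}
\operatorname{dist}(y(s),y(t))\lesssim\eps\ell+\int_s^t\D^{1/2}.
\end{equation}
We may assume that $y(t)$ stays within $2r_0$ of $y(t_1)$ at all calm times in $[t_1,t_2]$, and so work in one chart. Indeed, otherwise replace $t_2$ by the infimum of the calm times after $t_1$ at which the distance exceeds $r_0$. By \eqref{crude} and \eqref{fast}, the distance at the new $t_2$ lies between $r_0/2$ and $2r_0$, which contradicts \eqref{pin} for the shorter interval.

\emph{Step 1: a center at each scale.} Let $r_-=\eps\ell^2$, $r_+=\ell^{-4}$ and $r\in[r_-,r_+]$. Fix a radial cutoff $\chi$ between $B_1$ and $B_2$, and put
$$
Y_r(x)=x\,\chi(x/r),\qquad Z_r=-\Delta Y_r .
$$
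For a small constant $\kappa$, call a time \emph{$r$-admissible} if, for some $z$, the disc $B_{\kappa r}(z)$ has mass at least $8\pi-2\delta$ and the annulus $B_{3r}(z)\setminus B_{\kappa r}(z)$ has mass at most $\kappa$. At such a time consider
$$
F(X)=\int Y_r(x-X)\,u\,dA,\qquad \MM(X)=-\nabla F(X)=\int\nabla Y_r(x-X)\,u\,dA .
$$
We have $|F(z)|\lesssim\kappa r$. On $B_{r/2}(z)$, the matrix $\MM$ differs by $O(\kappa)$ from the mass of $B_{\kappa r}(z)$ times the identity. So $F$ has a unique zero $X_r$ in $B_{r/2}(z)$, and $|X_r-z|\lesssim\kappa r$. Any two choices of $z$ are within $2\kappa r$ of each other, so $X_r$ does not depend on $z$. By the implicit function theorem, it is $C^1$ on intervals of $r$-admissible times. Write $\MM_r=\MM(X_r)$.

At a calm time, \eqref{neck} and monotonicity give $|m(s)-\bar m|\lesssim1/\log\ell$ for $r_-/\ell\le s\le\ell r_+$. By \eqref{transport}, there is $c>0$ such that every time within path length $cr$ of a calm time is $r$-admissible.

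\emph{Step 2: its velocity.} Differentiating $F(X_r)=0$ gives $\MM_rX_r'=\int\nabla Y_r(x-X_r)J\,dx$. Hence $|X_r'|\lesssim\D^{1/2}$ and $|\MM_r'|\lesssim\D^{1/2}/r$. Define the corrector
$$
b_r=\int v\,Z_r(x-X_r)\,dx=\int(au-f)\,Y_r(x-X_r)\,dx=-\int f\,Y_r(x-X_r)\,dx .
$$
The last form shows that $|b_r|\lesssim r^2\D_+^{1/2}$. Differentiating the first form and integrating by parts,
\begin{align*}
b_r'&=\int\partial_tv\,Z_r(x-X_r)\,dx-\Big(\int(au-f)\nabla Y_r(x-X_r)\,dx\Big)X_r'\\
&=\int\partial_tv\,Z_r(x-X_r)\,dx-\MM_rX_r'+O(r\D_+).
\end{align*}
Consequently $\tilde X_r=X_r+\MM_r^{-1}b_r$ satisfies
\begin{equation}\label{velocity}
\tilde X_r'=V_r+O(r\D_+),\qquad V_r=\MM_r^{-1}\int\partial_tv\,Z_r(x-X_r)\,dx .
\end{equation}
Here $|V_r|\lesssim\D^{1/2}$, and $|\tilde X_r-y|\lesssim r$ at calm times.

\emph{Step 3: the fast times.} The fast times in $[t_1,t_2]$ form open intervals with calm endpoints. Call such an interval long if its path length exceeds $cr$. By \eqref{fast}, there are $O(1/(rL))$ long intervals. By \eqref{crude}, the total displacement of $y$ across them is $O(1/L)$. All remaining times are $r$-admissible, and there we integrate \eqref{velocity}. Using \eqref{fast} once more, and $r\int_0^T\D_+\lesssim\ell^{-3}$, we find
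\begin{equation}\label{eachr}
y(t_2)-y(t_1)=\int_{[t_1,t_2]\cap\,{\rm calm}}V_r\,dt+O(L^{-1}+\ell^{-3})\qquad\text{for every }r\in[r_-,r_+].
\end{equation}

\emph{Step 4: averaging over the scales.} Fix a calm time, put the origin at $y$, and set
$$
\theta_r=|m(3r)-\bar m|+\frac1r\int_{B_{3r}}|x|\,u\,dA .
$$
By \eqref{neck} and Fubini's theorem, $\int_{r_-}^{r_+}\theta_r\,dr/r\lesssim1$. Moreover $|X_r|\lesssim r\theta_r$ and $\MM_r=\bar mI+O(\theta_r)$, so
$$
V_r=\frac1{\bar m}\int\partial_tv\,Z_r(x)\,dx+O(\theta_r\D^{1/2}).
$$
The field $Z_r=r^{-1}Z_1(\cdot/r)$ is radial and supported in $r\le|x|\le2r$. Therefore $\int_{r_-}^{r_+}Z_r\,dr/r$ is a fixed multiple of $x/|x|^2$ for $2r_-<|x|<r_+$. It is $O(1/|x|)$ everywhere and vanishes outside $r_-\le|x|\le2r_+$. Its $L^2$ distance from the same multiple of $\mathbf 1_{\lambda<|x|<\rho}\,x/|x|^2$ is thus $O(\log^{1/2}\ell)$. Now \eqref{force} gives
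$$
\Big|\int_{r_-}^{r_+}V_r\,\frac{dr}r\Big|\lesssim(\D_+\log\ell)^{1/2}.
$$
Average \eqref{eachr} with respect to $dr/r$. Since $\log(r_+/r_-)\ge\ell/2$ and $\int_0^T\D_+^{1/2}\lesssim(T\ell)^{1/2}$, we obtain \eqref{pin}.
\end{proof}

\subsection{The limit}
We now restore the index $\eps$.

\begin{lemma}[Compactness]\label{lm:compact}
Let $T\ge1$, let $L$ be large, and let $\eps$ be small depending on $T$ and $L$. If $t_L\le T$, then one fixed ball of radius $C/L$ has mass at least $8\pi-2\delta$ at all times in $[t_L-L^{-3},T+1]$. In any case, for $s,t\le T$ and $\mathrm{Lip}(\varphi)\le1$,
\begin{equation}\label{equi}
\Big|\int\varphi\,\big(u_\eps(t)-u_\eps(s)\big)\,dA\Big|\le\frac CL+C_{L,T}|t-s|^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
On $[0,t_L]$ the path length from $s$ to $t$ is $O((L|t-s|)^{1/2})$, which gives \eqref{equi} there. Let $t_L\le T$. Convergence on $[0,T_{\max})$ shows that $t_L\ge L^{-3}$ for large $L$. By \eqref{fast}, the interval $[t_L,T+1]$ contains calm times, and each time in $[t_L-L^{-3},T+1]$ is within path length $C/L$ of one of them. By Lemma \ref{lm:pin}, the centers $y$ at these calm times lie within $C/L$ of a single point $z$. The first claim follows from \eqref{transport} after enlarging $C$.

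The complement of the ball has mass at most $8\pi-\delta$. Lemma \ref{lm:reg} gives $|\partial_tu_\eps|\le C_L$ outside the doubled ball for $t_L\le t\le T$. Normalizing $\varphi(z)=0$, we obtain \eqref{equi} on that interval as well.
\end{proof}

\begin{theorem}[Continuation and pinning]\label{th:limit}
Assume \eqref{mass}. Every sequence $\eps\to0$ has a subsequence along which $u_\eps(t)\,dA$ converges weakly, locally uniformly in $t\ge0$, to a weakly continuous family of measures $\mu(t)$ of mass $M$. The functions $v_\eps(t)$ converge in every $L^q$, $q<\infty$, to the solution of $\partial_tv=\Delta v-v+\mu$ with $v(0)=v_0$. There is $T_*\in[T_{\max},\infty]$ such that the following hold.
\begin{itemize}
\item[a)] Structure: the set $S=\{(x,t):\mu(t)(\{x\})>0\}$ is closed and has at most one point at each time. Every atom has mass at least $8\pi$. Off $S$ we have $\mu=u\,dA$ with $u>0$, the convergence holds in $C^{2,1}_{\rm loc}$ for $t>0$, and $(u,v)$ solves \eqref{KS} classically.
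\item[b)] Finite-energy phase: $\E_\eps(t)$ is bounded for each $t<T_*$, and $\mu(t)$ has no atom for almost every $t<T_*$. On $\Sigma\times(0,T_*)$ the flux $\nabla u-u\nabla v$ is locally integrable, and
\begin{equation}\label{weak}
\partial_t\mu=\nabla\cdot(\nabla u-u\nabla v)\quad\text{in distributions.}
\end{equation}
\item[c)] Pinning: if $T_*<\infty$, there is a point $x_*$ such that
$$
\mu(t)=\alpha(t)\,\delta_{x_*}+u(t)\,dA,\qquad\alpha(t)\ge8\pi,\qquad\text{for all }t\ge T_* .
$$
If $\Sigma$ is the double of $\Omega$, then $x_*\in\partial\Omega$.
\item[d)] Locking: let $T>T_*$. Then $\E_\eps(T)\to-\infty$. For all $t\ge T$ outside a set whose measure tends to zero, the radius of the aggregate satisfies $\eps\lesssim\lambda\lesssim\eps\ell^{1/2}$.
\item[e)] Low energy: if $\E(u_0,v_0)\le-2L_0(\Sigma,M,N_0)$, then $T_*\lesssim|\E(u_0,v_0)|^{-3}<\infty$.
\end{itemize}
\end{theorem}

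\begin{proof}
The convergence follows from \eqref{equi}, the Arzel\`a--Ascoli theorem and Duhamel's formula. By Helly's theorem, we may assume that the monotone functions $\E_\eps$ converge pointwise in $[-\infty,\infty)$. Let $T_*$ be the supremum of the times at which the limit is finite. Clearly $T_*\ge T_{\max}$.

a) Suppose $t>0$ and $\mu(t)(\{x\})<8\pi$. Then Lemma \ref{lm:reg} applies on a fixed cylinder around $(x,t)$ for all small $\eps$. Since $M<16\pi$, this proves everything except positivity. Each time slice of the complement of $S$ is connected. If $u$ vanished at one point, the strong maximum principle would make it vanish on that slice and on all earlier ones. This contradicts $u_0>0$.

b) Let $T<T_*$, so that $\int_0^T\D$ is bounded. For $z=1/u_\eps$ we compute
$$
\frac d{dt}\int z^2+6\int p'(u_\eps)|\nabla z|^2=3\int z^2\Delta v_\eps\le3\int z^2(\partial_tv_\eps+v_\eps)\lesssim\D_+^{1/2}\|z\|_{L^2}\|z\|_{H^1}.
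$$
By Gronwall's lemma, $z$ is bounded in $L^2(0,T;H^1)$. By Fatou's lemma, for almost every $t<T$ the quantity $\D+\|z\|_{H^1}$ is bounded along a subsequence. At such a time the limit satisfies
$$
1/u\in H^1,\qquad \Delta v+\mu\in L^2,\qquad \int u|\nabla w|^2<\infty,\quad\text{where }w=\log u-v .
$$
Suppose it has an atom. Center a chart there, and let $\langle\cdot\rangle_j$ be the mean over $2^{-j-1}<|x|<2^{-j}$. Poincar\'e's inequality gives $\langle1/u\rangle_j\lesssim j^{1/2}$, and then
$$
|\langle w\rangle_{j+1}-\langle w\rangle_j|\lesssim j^{1/4}\Big(\int_{2^{-j-2}<|x|<2^{-j}}u|\nabla w|^2\Big)^{1/2}.
$$
Summation yields $|\langle w\rangle_j|\lesssim j^{3/4}$. On the other hand, $\langle\log u\rangle_j\le2j\log2+C$ by Jensen's inequality. Also $\langle v\rangle_j\ge4j\log2-C$, because the atom has mass at least $8\pi$. Thus $\langle w\rangle_j\le-2j\log 2+C$, a contradiction.

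The fluxes $J_\eps$ are bounded in $L^2(0,T;L^1)$ and converge uniformly at each positive time without atom. They therefore converge in $L^1$, which gives \eqref{weak}.

c) Let $T>T_*$. For each large $L$ and each $t>T_*$, we have $t_L\le t$ when $\eps$ is small. Along a subsequence, the balls of Lemma \ref{lm:compact} converge to a closed ball of radius $C/L$ whose $\mu(t)$-measure is at least $8\pi-2\delta$ for all $t\in(T_*,T]$. Letting $L\to\infty$, we find one point $x_*$ that is an atom at all these times. By a), it does not depend on $T$, and it is also an atom at time $T_*$. On a double, the unique atom is fixed by the reflection.

d) This follows from Lemma \ref{lm:calm}, since $L$ can be taken arbitrarily large.

e) Take $L=|\E(u_0,v_0)|/2$, so that $t_L=0$ for small $\eps$. At a time without atom, $u_\eps$ stays bounded, so that time is fast for all small $\eps$. By \eqref{fast} and Fatou's lemma, the times without atom have measure $O(L^{-3})$. Now apply b).
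\end{proof}

\begin{remark}
Data as in e) exist for each $M\in(8\pi,16\pi)$. Concentrate $u_0$ at scale $s$ around a point, chosen on $\partial\Omega$ in the case of a double, and take $v_0=(1-\Delta)^{-1}u_0$. Then one may take $N_0=M$, and $\E(u_0,v_0)=-(G(M)+o(1))\log(1/s)\to-\infty$ as $s\to0$.
\end{remark}

\section{Growth of the aggregate}\label{sec:growth}

Let $T_*<\infty$. Theorem \ref{th:limit} still allows the atom to eject cells. This must be excluded by a separate argument, since the remaining mass need not be small and could reverse the drift near $x_*$.

\subsection{Rescaled limits}
Center a chart at $x_*$ and dilate it so that $a(0)=1$. For $t\ge T_*$, the mass off $x_*$ is at most $8\pi-\delta$. Lemma \ref{lm:reg} therefore gives
\begin{equation}\label{scalebounds}
|x|^2u+|x||\nabla v|\lesssim1\qquad\text{for }0<|x|\le c\min\{1,(t-T_*)^{1/2}\},
\end{equation}
with the corresponding bounds on derivatives. The identity
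\begin{equation}\label{weak0}
\frac d{dt}\int\varphi\,d\mu=\int\partial_t\varphi\,d\mu+\int u\,(\Delta\varphi+\nabla v\cdot\nabla\varphi)\,dx
\end{equation}
holds for compactly supported $C^2$ functions that are constant in $x$ near the origin, by Theorem \ref{th:limit} a). By \eqref{scalebounds} and dominated convergence, it extends to those with $\nabla\varphi(0,t)=0$.

Let $\K$ be the set of limits of rescalings of $(\mu,\nabla v)$ by $r_n\to0$ around $(x_*,t_n)$, where $(t_n-T_*)/r_n^2\to\infty$. Convergence is vague for the measures, locally uniformly in time, and classical off the origin. By \eqref{scalebounds} and \eqref{weak0}, every such sequence has a convergent subsequence. The set $\K$ is sequentially compact, by a diagonal argument, and it is invariant under rescalings and time shifts.

Each element of $\K$ has the form $\mu(t)=\alpha(t)\delta_0+u\,dx$, $t\in\R$, with $\alpha\ge8\pi$. It satisfies \eqref{scalebounds} for all $x\ne0$, and it satisfies \eqref{weak0}. Testing with large cutoffs shows that its total mass is constant and at most $M$. Finally, if $\Gamma_s$ is the heat kernel,
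\begin{equation}\label{potential}
\nabla v(t)=\int_0^\infty\nabla\Gamma_s*\mu(t-s)\,ds .
\end{equation}
Indeed, the difference of the two sides is caloric on $\R^2\times\R$ and bounded in $L^{2,\infty}(\R^2)$, so it vanishes.

\begin{lemma}[Absorption]\label{lm:abs}
Consider an element of $\K$, or the limit of Theorem \ref{th:limit} with $t>T_*$ and $r$ small. Suppose that $x\cdot\nabla v\le-3$ for $0<|x|<r$ during $[t,t+r^2]$. Then $\alpha$ is nondecreasing on this interval, and
$$
\alpha(t+r^2)\ge\alpha(t)+\frac13\int_{B_{r/2}}u(t)\,dA .
$$
\end{lemma}

\begin{proof}
Let $\tau=t+r^2-s$ and $\psi(x,s)=1-|x|^2/\tau$. Where $\psi>0$,
$$
a\,\partial_s\psi+\Delta\psi+\nabla v\cdot\nabla\psi\ge\frac{-2-4+6}{\tau}=0 .
$$
By convexity and \eqref{weak0}, $\int\psi_+^3\,d\mu(s)$ is nondecreasing in $s$. By weak continuity, its limit as $\tau\to0$ is at most $\alpha(t+r^2)$. This proves the inequality, since $(3/4)^3>1/3$. Applying it to subintervals gives the monotonicity.
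\end{proof}

\begin{lemma}[A Liouville property]\label{lm:liouville}
Every element of $\K$ has $u\equiv0$. Consequently $\alpha$ is constant and $x\cdot\nabla v=-\alpha/2\pi\le-4$.
\end{lemma}

\begin{proof}
\emph{Step 1: a quiet past.} We show that, for some $\eta>0$, the bound $|x|^2u\le\eta$ for $t\le0$ implies $u=0$ for $t\le0$. Use \eqref{potential} to compute $x\cdot\nabla v(x,t)$. The atom contributes at most $-4$. The mass in $B_{|x|/2}$ contributes a nonpositive amount. The rest contributes at most
$$
\frac{\eta|x|}{2\pi}\int_{|z|>|x|/2}\frac{dz}{|z|^2|x-z|}\lesssim\eta .
$$
For small $\eta$ we thus have $x\cdot\nabla v\le-3$ for all $x\neq0$ and $t\le0$. By Lemma \ref{lm:abs}, $\alpha$ is nondecreasing there, with a limit $\alpha_-$ at $-\infty$. The same lemma with $r^2=|t|/2$ shows that the integral of $u(t)$ over $|x|<|t|^{1/2}/3$ tends to zero as $t\to-\infty$.

Now rescale around $t=0$ by factors tending to infinity, and take a limit in $\K$. For $t<0$ this limit equals $\alpha_-\delta_0$ on $|x|<|t|^{1/2}/3$, and hence on all of $\R^2$ by the strong maximum principle. By continuity it equals $\alpha_-\delta_0$ at $t=0$. But at $t=0$ its atom is the total mass of the original element. So that mass equals $\alpha_-$, and $u=0$ for $t\le0$.

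\emph{Step 2: parents.} Call $(x,t)$ \emph{active} if $|x|^2u(x,t)\ge\eta$. By Step 1, every element with $u\not\equiv0$ has an active point. Moreover, there is $K$ such that each active point $(x,t)$ of each element has an active \emph{parent} $(x',t')$ with
$$
K^{-1}\le\frac{|x'|}{|x|}\le K,\qquad K^{-1}\le\frac{t-t'}{|x|^2}\le K .
$$
Otherwise compactness would give an element with $|x|^2u\le\eta$ for $t\le0$ and an active point at time $0$, contrary to Step 1.

The derivative bounds give $|x'|^2u\ge\eta/2$ on a parabolic neighborhood of $(x',t')$ of size comparable to $|x'|$. Harnack's inequality for the linear equation satisfied by $u$ then has two consequences. First, for some $\kappa>0$ that depends only on $\K$,
\begin{equation}\label{ring}
\int_{|x'|/2<|z|<2|x'|}u(z,s)\,dz\ge\kappa\qquad\text{for }t'\le s\le t .
\end{equation}
Second, for each $\theta>0$, the integral of $u$ over $B_{\theta|x|/2}$ at time $(t+t')/2$ is at least some $c(\theta)>0$.

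\emph{Step 3: minimal mass.} Suppose that there are elements with $u\not\equiv0$, and let $M_c$ be the infimum of their total masses. Choose one whose mass is below $M_c+\kappa$. Starting at an active point and taking parents, we obtain points $(x_j,t_j)$ with $t_0>t_1>\cdots$. We claim that, for some $\theta>0$,
\begin{equation}\label{inward}
z\cdot\nabla v(z,s)\le-3\qquad\text{for }0<|z|<\theta|x_j|,\quad t_{j+1}\le s\le t_j,\quad j\ge0 .
\end{equation}
If not, there are violating points $(z_n,s_n)$ with $|z_n|/|x_{j_n}|\to0$. Rescale by $|z_n|$ around the time $s_n$ and take a limit in $\K$. The mass in \eqref{ring} escapes to infinity, so the limit has total mass below $M_c$. It therefore has $u\equiv0$ and $z\cdot\nabla v\le-4$. This contradicts the choice of $(z_n,s_n)$ and proves \eqref{inward}.

We may assume $\theta^2\le1/(2K)$. By \eqref{inward} and Lemma \ref{lm:abs}, $\alpha$ is nondecreasing on each $[t_{j+1},t_j]$ and gains at least $c(\theta)/3$ there. Since $8\pi\le\alpha\le M$, this is impossible.
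\end{proof}

\subsection{Total collapse}
We can now return to the limit of Theorem \ref{th:limit}.

\begin{theorem}[Growth and total collapse]\label{th:growth}
Assume \eqref{mass} and $T_*<\infty$. Then the following hold.
\begin{itemize}
\item[a)] Growth: $\alpha$ is continuous and strictly increasing on $(T_*,\infty)$.
\item[b)] Total collapse: $M-\alpha(t)\le Ce^{-c(t-T_*)}$ for some $c>0$. In particular, $\mu(t)\to M\delta_{x_*}$ in total variation.
\item[c)] Weak formulation: the flux $\nabla u-u\nabla v$ is locally integrable on $\Sigma\times(T_*,\infty)$, and \eqref{weak} holds there. Thus the atom carries no flux.
\end{itemize}
\end{theorem}

\begin{proof}
Lemma \ref{lm:liouville} and the definition of $\K$ give $\theta\in(0,1)$ such that
$$
x\cdot\nabla v\le-3\qquad\text{for }0<|x|\le\theta\min\{1,(t-T_*)^{1/2}\}.
$$

a) Lemma \ref{lm:abs} and $u>0$ show that $\alpha$ is strictly increasing. It is upper semicontinuous because $\mu$ is weakly continuous, and so it is right-continuous. Now let $t_0>T_*$. By Lemma \ref{lm:abs}, the integral of $u(t)$ over $|x|<(t_0-t)^{1/2}/3$ tends to zero as $t\uparrow t_0$. A limit of rescalings around $(x_*,t_0)$ therefore has the atom $\alpha(t_0-)$ at negative times, and the atom $\alpha(t_0)$ at time zero. These are equal by Lemma \ref{lm:liouville}.

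b) Let $t\ge T_*+2$. By Lemma \ref{lm:reg}, the drift is bounded outside $B_{\theta/8}$, uniformly for times after $T_*+1$. Harnack's inequality and Lemma \ref{lm:abs} give
$$
M-\alpha(t)=\int_\Sigma u(t)\,dA\lesssim\int_{B_{\theta/2}}\big(u(t)+u(t+1)\big)\,dA\lesssim\alpha(t+2)-\alpha(t).
$$
Thus $M-\alpha$ shrinks by a fixed factor in each time interval of length $2$.

c) Let $I\subset(T_*,\infty)$ be a compact interval. For small $r$, Lemma \ref{lm:abs} gives
$$
\int_I\int_{B_{r/2}}u\lesssim\int_I\big(\alpha(t+r^2)-\alpha(t)\big)\,dt\lesssim r^2 .
$$
Apply this on a slightly larger interval, together with \eqref{scalebounds} and interior estimates for the linear equation satisfied by $u$. We get $\int_I\int_{r<|x|<2r}|\nabla u-u\nabla v|\lesssim r$. Summation over dyadic $r$ shows that the flux is integrable. Equation \eqref{weak} holds for test functions that are constant near $x_*$, and it now extends to all test functions by approximation with bounded gradients.
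\end{proof}

\begin{remark}
The centered blowup test of \cite{BBG} is symmetric about the midlines of a square. It is therefore a problem on a torus, with $M\approx10\pi$, which lies in the range \eqref{mass}. Theorem \ref{th:limit} d) is a counterpart of the locking seen there, with $\eps$ in place of $h$. The boundary test of \cite{BBG} has $M\approx20\pi$ on the double and lies outside this range.
\end{remark}

\begin{remark}
The bound $M<16\pi$ ensures that only one aggregate is present. For larger masses, several aggregates may lie at a distance that vanishes with $\eps$, and the balance \eqref{force} then controls only a weighted sum of their velocities. Also, Theorem \ref{th:limit} b) does not exclude atoms that form and dissolve on a null set of times before $T_*$. We expect that pinning holds for all masses and that $T_*=T_{\max}$ for generic data, but we have proved neither.
\end{remark}

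\end{document}
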